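\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\title{On sparse pseudorandom digraphs: Directed expanders are Hamiltonian.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Corollary}{Corollary}[section]
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}
\def\eps{\varepsilon}
\def\La{\Lambda}
\def\pr{\mathrm{P}}
\def\ex{\mathrm{E}}
\newcommand{\pf}[1]{\par\smallskip\noindent{\bf Proof of #1.}\ }

\begin{document}
\maketitle
\begin{center}\small
Mathematics Subject Classifications: 05C45, 05C20, 05C48, 05C50, 60C05\\
Keywords: digraphs, expanders, Hamilton cycles, rotations, edge density
\end{center}

\begin{abstract}
We prove the directed form of the Krivelevich--Sudakov conjecture: a $d$-regular digraph
has a directed Hamilton cycle whenever the second singular value of its adjacency matrix
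is at most $d/C$, where $C$ is an absolute constant.
\end{abstract}

\section{Introduction}

P\'osa~\cite{Po} proved in 1976 that a random graph with $Cn\ln n$ edges is Hamiltonian
with high probability (whp). Robinson and Wormald~\cite{RW} later proved the same for a random
$d$-regular graph, for every fixed $d\ge3$. Which deterministic property of these graphs is
responsible? Krivelevich and Sudakov~\cite{KS} proposed a spectral answer. Let $\lambda$ be the
largest absolute value of a nontrivial eigenvalue of a $d$-regular graph. They showed that
a ratio $d/\lambda$ of roughly $\ln n$ forces a Hamilton cycle, and conjectured that a large
constant would do. Glock, Munh\'a Correia and Sudakov~\cite{GMS} lowered the ratio to
$C(\ln n)^{1/3}$, and Ferber, Han, Mao and Vershynin~\cite{FHMV} confirmed the conjecture for
$d\ge\ln^6n$. It was proved in full by Dragani\'c, Montgomery, Munh\'a Correia, Pokrovskiy and
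Sudakov~\cite{DMMPS}. Very recently Brada\v c and Janzer~\cite{BJ}, and then
M\"uyesser~\cite{Mu}, showed that a much smaller spectral gap suffices when $d$ is at least
polylogarithmic.

The proof in~\cite{DMMPS}, which covers bounded degrees, depends on P\'osa's rotation, and this
operation reverses a segment of a path. In a digraph only the following move remains;
see~\cite{F,CFM}. Take a family of disjoint directed paths, the last vertex $x$ of one of them,
and an edge $x\to y$. Add this edge and delete the edge that entered $y$. The old predecessor
of $y$ is now an endpoint. If $y$ lies on the path of $x$, however, the move splits off a cycle,
and there is no way to prevent this. Let us say that the rotation is then \emph{blocked}.
However well the digraph expands, all rotations at a given endpoint may be blocked.

Accordingly, less is known for digraphs. Cooper, Frieze and Molloy~\cite{CFM} proved that a random
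$d$-regular digraph is whp Hamiltonian for $d\ge3$. Cooper and Frieze~\cite{CF} recently treated
random digraphs with $cn$ edges and all in- and out-degrees at least two, for large $c$. The
deterministic expansion criteria that we know of need linear degree~\cite{KOT}, or at least
polylogarithmic degree~\cite{FKL,FNNPS}.

Frieze and Pittel~\cite{FP} faced a comparable shortage of rotations in random graphs of minimum
degree three. Their remedy was to study the subgraph spanned by the endpoints and their
neighbours. They showed that it has more edges than vertices, and then ruled out small subgraphs
of this kind by a first moment count. Thus a failure of rotations has to be paid for in edge
density. We use none of their lemmas, but a loosely analogous density bound appears in our argument for deterministic digraphs.

Write $\sigma_2$ for the second largest singular value. If $X$ is doubly stochastic and $J$ is the
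all-ones matrix, then $\sigma_2(X)=\|X-J/n\|$.

\begin{Theorem}\label{main}
There is an absolute constant $\eps>0$ with the following property. If $X$ is a doubly stochastic
$n\times n$ matrix, $n\ge2$, and $\sigma_2(X)\le\eps$, then the digraph with edge set
$\{x\to y:X(x,y)>0\}$ has a directed Hamilton cycle.

In particular, a digraph with all in- and out-degrees equal to $d\ge1$, whose adjacency matrix $A$
satisfies $\sigma_2(A)\le\eps d$, is Hamiltonian.
\end{Theorem}

The symmetric case contains the conjecture of~\cite{KS}. Here are two consequences that use the
directions.

\begin{Corollary}\label{cor}\
\begin{enumerate}[(i)]
\item In a $d$-regular bipartite graph with $d\ge2$ and second largest eigenvalue at most $\eps d$,
every perfect matching extends to a Hamilton cycle.
\item For any group of order $n$, the Cayley digraph defined by $t\ge16\eps^{-2}\ln n$
independent uniform elements has a directed Hamilton cycle with probability at least $1-2/n$.
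\end{enumerate}
\end{Corollary}

For (i), order the two sides so that the matching is the diagonal, and apply the theorem to the
normalized biadjacency matrix. For (ii), let $X$ be the average of the $t$ permutation matrices.
The matrix Hoeffding inequality~\cite[Theorem 1.3]{Tr}, applied to the self-adjoint dilation, gives
$\pr(\|X-J/n\|>\eps)\le2ne^{-\eps^2t/8}$.

Edge density enters the proof twice. In Section~\ref{sparsify} we pass to a regular spanning
subdigraph of constant degree whose small sets are sparse and whose girth is logarithmic.
In that subdigraph we take a uniformly random $1$-factor containing a fixed gadget, the router.
Each blocked rotation near a vertex adds a cycle to the subgraph formed by a ball and the paths
that cross it. A first moment count shows that all these subgraphs have boundedly many more edges
than vertices (Section~\ref{density}). So most rotations are not blocked, and we can attach all
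cycles of the $1$-factor to the router at once (Section~\ref{absorb}). The router then merges them.

Several tools are borrowed. Routers come from the sorting network method of~\cite{HMMP,DMMPS}.
Ours is a directed variant of the Hamilton routers of Bowtell, Montgomery, M\"uyesser and
Pokrovskiy, as described in~\cite{Mu}. Random walks with prescribed ends serve as connecting paths
in~\cite{BJ}. Lemma~\ref{switch} is a switching argument in the manner of McKay~\cite{Mc}.
The local lemma was used to find expanding subgraphs by Frieze and Molloy~\cite{FM}, and
subgraphs of large girth by Kun~\cite{Kun}.

\section{Rotations in a regular digraph of large girth}\label{rot}

Distances, balls $B(w,a)$ and girth always refer to the underlying undirected multigraph. A digraph
is $k$-regular if all its in- and out-degrees equal $k$. Put $\gamma=10^{-6}$.
Sections~\ref{rot}--\ref{absorb} prove the following.

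\begin{Theorem}\label{girth}
There is $k_0$ such that, for $k\ge k_0$ and $n\ge n_0(k)$, every $k$-regular digraph $D$ on $n$
vertices with $\sigma_2(A)\le(1-2\gamma)k$ and girth at least $\frac13\log_kn$ is Hamiltonian.
\end{Theorem}

Fix such a $D$. Throughout, $k$ is a sufficiently large constant and $n\to\infty$. Set
\begin{equation}\label{par}
\begin{gathered}
K=1000,\quad M=10K,\quad r=\lfloor10^{-6}\log_kn\rfloor,\quad \La=k^r,\quad L=\La^{12},\\
\rho=30r,\quad R=200r,\quad m=10^4r,\quad h=\lceil4\gamma^{-1}\ln n\rceil .
\end{gathered}
\end{equation}
Let $\ell$ be the least integer with $\ell\ge4h$ and $\ell\equiv2\pmod 6$. Then
$\ell\le20\gamma^{-1}\ln n$, while $\La=\Theta(n^{10^{-6}})$. Also $|B(w,a)|\le k^{2a}$ for $a\ge2$.
The girth exceeds $30m$, which has these consequences.
\begin{itemize}
\item[(G)] A non-backtracking walk of length at most $10m$ is the only shortest path between its
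ends. A ball of radius at most $10m$ induces a tree, and contains every path of length at most
$10m$ whose ends it contains. A path inside such a ball has at most $2j+1$ vertices within
distance $j$ of the centre.
\end{itemize}
Call a vertex set $U$ \emph{thin} if
$$
|U\cap B(w,j)|\le M(j+1)^2\qquad\text{for all }w\text{ and all }0\le j\le2r .
$$

A \emph{$1$-factor} is a $1$-regular spanning subdigraph; one exists by Hall's theorem. We identify
a $1$-factor $F$ with its permutation matrix, and write $x^+$, $x^-$ for the successor and the
predecessor of $x$. A \emph{rotation} takes $x$ to $z$ if $z\ne x$ and $x\to z^+$ is an edge of $D$.
A random step and a random rotation have the transition matrices
$$
P=\frac Ak,\qquad T=T_F=\frac{(A-F)F^\top}{k-1}.
$$
A $T$-walk $x_0,x_1,\dots$ traces the walk
$x_0\to x_1^+\leftarrow x_1\to x_2^+\leftarrow x_2\cdots$. Its edges lie alternately outside and
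inside $F$, so it is non-backtracking. Suppose that $x_j=x_0$ and that $x_0,\dots,x_{j-1}$ are
distinct. Replacing each edge $x_i\to x_i^+$ by $x_i\to x_{i+1}^+$ then gives another $1$-factor.
We call this \emph{switching} along the closed walk.

Let $S$ be $P$, $T$ or the transpose of one of them. Then $S$ is doubly stochastic, and by (G)
\begin{equation}\label{spread}
S^a(w,x)\le(k-1)^{-a}\,\mathbf 1\{x\in B(w,2a)\},\qquad1\le a\le m .
\end{equation}
Moreover $\sigma_2(S)\le(\sigma_2(A)+1)/(k-1)\le1-\gamma$, so that
\begin{equation}\label{mix}
S^t(w,x)=(1\pm n^{-3})/n,\qquad t\ge h .
\end{equation}
A \emph{bridge} from $u$ to $u'$ is an $S$-walk $x_0=u,x_1,\dots,x_\ell$ conditioned on $x_\ell=u'$.
Write $|t|=\min\{t,\ell-t\}$. Call times $t<t'$ \emph{distant} if $t'-t\ge\rho$ and
$t+\ell-t'\ge2\rho$.

\begin{Lemma}\label{bridge}
Every bridge has the following properties.
\begin{enumerate}[(i)]
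\item If $f\ge0$ and $1\le a\le\min\{|t|,m\}$, then
$$
\ex f(x_t)\le2(k-1)^{-a}\max_w\sum_{x\in B(w,2a)}f(x).
$$
When $a=|t|$, it suffices to take $w\in\{u,u'\}$.
\item If $U$ is thin, then $\pr(x_t\in U\text{ for some }0<t<\ell)\le50M/k$.
\item Let $\sim$ be a symmetric relation in which each vertex is related to at most $N$ vertices.
If $t,t'$ are distant, then $\pr(x_t\sim x_{t'})\le2N\La^{-15}$.
\end{enumerate}
\end{Lemma}

\pf{Lemma \ref{bridge}}
Suppose that $j'-j\ge h$. By \eqref{mix},
\begin{equation}\label{free}
\parbox{0.85\textwidth}{the joint law of $(x_0,\dots,x_j)$ and $(x_\ell,\dots,x_{j'})$ is at most twice
that of an $S$-walk from $u$ and an independent $S^\top$-walk from $u'$.}
\end{equation}
For (i), we may assume that $t\le\ell/2$. Use \eqref{free} with $j=t$, $j'=\ell$, condition on the
position of the free walk at time $t-a$, and apply \eqref{spread}.

For (ii), take $a=\min\{|t|,r\}$ in (i). The probability is at most
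$$
4M\sum_{a\ge1}\frac{(2a+1)^2}{(k-1)^a}+\frac{2\ell M(2r+1)^2}{(k-1)^r}\le\frac{50M}k .
$$

For (iii), one of the intervals $[0,t]$, $[t,t']$, $[t',\ell]$ has length at least $h$. Use it as
$[j,j']$ in \eqref{free}. In each case one of the two vertices is obtained, given the other, by at
least $\rho$ free steps. So it takes any given value with probability at most
$(k-1)^{-\rho}\le\La^{-15}$.\qed

\medskip
For an edge set $H$, let $\Omega_H$ be the set of $1$-factors containing $H$. Our next lemma says
that a random member of $\Omega_H$ continues a path almost as a random walk would.
Put $\eta=60M/k$.

\begin{Lemma}\label{switch}
Suppose that $V(H)$ is thin and $\Omega_H\ne\emptyset$, and let $F$ be uniform on $\Omega_H$.
\begin{enumerate}[(i)]
\item If $x$ is not the tail of an edge of $H$, then $\pr(x^+=y)\le2/k$ for every $y$. Likewise,
if $y$ is not the head of an edge of $H$, then $\pr(y^-=x)\le2/k$ for every $x$.
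\item If the edges of $H'\supseteq H$ have distinct tails and distinct heads, and $V(H')$ is thin, then
$\pr(H'\subseteq F)\ge\bigl((1-\eta)/k\bigr)^{|H'\setminus H|}$.
\end{enumerate}
\end{Lemma}

\pf{Lemma \ref{switch}}
Suppose that $x$ is not a tail in $H$, and let $\Omega(y)=\{F\in\Omega_H:x^+=y\}$. Take distinct
out-neighbours $y,y'$ of $x$ such that $y$ is not a head in $H$. We claim that
\begin{equation}\label{ratio}
|\Omega(y)|\ge(1-\eta)|\Omega(y')| .
\end{equation}
By \eqref{mix}, for every $1$-factor there are $(1\pm n^{-3})N_0$ $T$-walks of length $\ell$ between
any two vertices, where $N_0=(k-1)^\ell/n$.

Fix $F\in\Omega(y')$, and take a $T_F$-bridge from $y^-$ to $x$. The rotation from $x$ to $y^-$
completes it to a closed walk. Call the bridge good if its $\ell+1$ vertices are distinct and its
interior avoids $V(H)$. Two times that are not distant are joined, along the closed walk, by between
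$1$ and $2\rho$ rotations. By (G) they give different vertices. So, by Lemma~\ref{bridge}(ii) and
(iii), at least $(1-55M/k)N_0$ bridges are good.

Neither $x$ nor $y^-$ is a tail in $H$. Hence switching along a good closed walk gives a member
$F'$ of $\Omega(y)$. The reversed closed walk is a $T_{F'}$-walk whose first rotation uses the edge
$x\to y'$, and switching along it restores $F$. So each $F'$ arises at most $(1+n^{-3})N_0$ times.
This proves \eqref{ratio}.

At least $k-4M$ out-neighbours $y$ of $x$ are not heads in $H$. Summing \eqref{ratio} over them
gives the first half of (i), and reversing all edges gives the second. Summing \eqref{ratio} over
$y'$ instead gives $\pr(x^+=y)\ge(1-\eta)/k$. Part (ii) follows by adding the edges of
$H'\setminus H$ one at a time.\qed

\section{A thin router}\label{router}

A \emph{unit} has vertices $a_i,b_i$, $i\in\mathbb Z_\ell$, \emph{straight} edges $a_i\to b_i$ and
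\emph{crossed} edges $a_i\to b_{i+1}$. These $2\ell$ edges form its \emph{ring}. For
$0\le i\le\ell-3$ it also has a \emph{rung}, a directed path of length $\ell$ from $b_i$ to $a_{i+2}$
through new vertices. Its inputs are $a_0,a_1$, and its outputs are $b_{\ell-2},b_{\ell-1}$.

As $\ell$ is even, the rungs and the straight edges form two paths that cover the unit. One runs from
$a_0$ to $b_{\ell-2}$, the other from $a_1$ to $b_{\ell-1}$. As $\ell\equiv2\pmod3$, the rungs and the
crossed edges also form two covering paths, which pass in order through
$$
a_0,a_3,\dots,a_{\ell-2},b_{\ell-1}\qquad\text{and}\qquad
a_1,a_4,\dots,a_{\ell-1},a_2,a_5,\dots,a_{\ell-3},b_{\ell-2}.
$$
So exchanging straight and crossed edges interchanges the two outputs.

A \emph{router} consists of disjoint units placed at the nodes of a rooted binary tree. Each unit other
than the root receives a \emph{link}, a directed path of length $\ell$ from an output of its parent
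to its own input $a_0$. Siblings use different outputs. Given a router $\Gamma\subseteq D$, let
$H_0$ be the set of its edges that are not crossed. These have distinct tails and distinct heads.

\begin{Lemma}\label{merge}
If some $F\in\Omega_{H_0}$ has no cycle disjoint from $\Gamma$, then $D$ is Hamiltonian.
\end{Lemma}

\pf{Lemma \ref{merge}}
Exchanging straight and crossed edges in any set of units gives a $1$-factor whose cycles all still
meet $\Gamma$. Choose the set so that the number of cycles is least. If the two paths of some unit
lay on different cycles, an exchange in that unit would merge them. So each unit lies on one cycle.
Because of the links, it is the same cycle for all units, and hence it is the only cycle.\qed

\medskip
Put $q=\lceil n/\La^9\rceil$.

\begin{Lemma}\label{embed}
$D$ contains a router $\Gamma$ with at least $q/2$ units such that
\begin{equation}\label{thinG}
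|V(\Gamma)\cap B(w,j)|\le8(j+1)^2\qquad\text{for all }w\text{ and all }j\le2r .
\end{equation}
\end{Lemma}

\pf{Lemma \ref{embed}}
Let $\Gamma^*$ be an abstract router with $q$ units, on a tree of depth at most $2\ln n$. We count the
interior of a link as part of the unit it enters, so a unit has at most $2\ell^2$ vertices.
Fix a $1$-factor $F_0$. Give each edge $e$ of $\Gamma^*$ a doubly stochastic matrix $S_e$: it is $F_0$
for straight edges, $(A-F_0)/(k-1)$ for crossed edges, and $P$ for all others. Choose a map
$\phi:V(\Gamma^*)\to V(D)$ with probability proportional to
\begin{equation}\label{weight}
\prod_{e=(u\to v)}S_e(\phi u,\phi v).
\end{equation}
The total weight is positive by \eqref{mix}. A map of positive weight is a homomorphism, and it sends
paths of the underlying graph to non-backtracking walks.

Fix $u,v$ at distance more than $4r$ in $\Gamma^*$. We find the law of $(\phi u,\phi v)$ by summing
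\eqref{weight} over other vertices, in three stages.
\begin{enumerate}[(1)]
\item In each rung and link, choose $h$ consecutive edges that have neither $u$ nor $v$ as an
interior vertex. Summing over the interior gives an entry of $P^h$. What is left is a disjoint union
of rings with pendant paths.
\item Sum over the pendant paths that contain neither $u$ nor $v$. This gives a factor $1$.
\item In each ring, choose an arc from some $a_i$ to $a_{i+h}$ whose interior contains neither $u$,
nor $v$, nor the foot of a remaining pendant path. Summing over the interior gives an entry of
$T_{F_0}^h$.
\end{enumerate}
A forest containing $u$ and $v$ remains. We used at most $n$ matrix entries, each equal to
$(1\pm n^{-3})/n$. So the law of $\phi$ on the forest is at most twice the law defined by the weights
\eqref{weight} of the forest alone. Under the latter law the components are independent, each vertex has
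a uniform image, and the images along a path form a Markov chain.

If $u,v$ lie in different components, the chance that $\phi v\in B(\phi u,4r)$ is therefore at most
$2\La^8/n$. Suppose that they lie in one component. Then their units are at distance at most $2$ in the
tree. If the path between $u$ and $v$ has length at most $10m$, then (G) shows that
$\phi v\notin B(\phi u,4r)$. Otherwise, consider its last $2m$ edges. At least $m$ of them are not
straight, and each of these is a uniform choice among at least $k-1$ edges. Different choices lead to
different vertices. So the chance is at most $2\La^8(k-1)^{-m}\le\La^{-100}$.

Call a unit \emph{spoiled} if it contains a vertex $u$ such that $\phi v\in B(\phi u,4r)$ for some $v$
at distance more than $4r$ from $u$ in $\Gamma^*$. The probability of this is at most
$$
2\ell^2\bigl(20\ell^2\La^{-100}+2\ell^2q\cdot2\La^8/n\bigr)\le\La^{-1/2}.
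$$
Discard every spoiled unit and all its descendants. The expected number discarded is $o(q)$, so for
some $\phi$ a router with at least $q/2$ units survives.

If two surviving vertices have images at distance at most $4r$, then by (G) they are at the same
distance in $\Gamma^*$. Thus $\phi$ embeds the surviving router; call the image $\Gamma$. Moreover,
for $j\le2r$ the preimage of $V(\Gamma)\cap B(w,j)$ lies in a ball of radius $2j$ of $\Gamma^*$.
Such a ball contains at most $4j+1$ ring vertices, each attached to at most one rung or link.
It has at most $(4j+1)(2j+2)\le8(j+1)^2$ vertices.\qed

\medskip
Fix this $\Gamma$. By Lemma~\ref{switch}(ii) with $H=\emptyset$, we have $\Omega_{H_0}\ne\emptyset$.
Call the input $a_1$ of a unit an \emph{entry}. There are at least $q/2$ entries, and none is a head
in $H_0$.

\section{Edge density around the pieces of a random $1$-factor.}\label{density}

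Let $F\in\Omega_{H_0}$. The components of $F-V(\Gamma)$ are its \emph{pieces}. A piece is either a
directed path, after which $F$ enters $\Gamma$, or a directed cycle, which we call \emph{stray}.
A \emph{strand} of a ball is a component of the part of a piece that lies in the ball. A stray cycle $C$
is \emph{linked} to a vertex $v$ if some piece meets $B(v,R)$ and also comes within distance $R$ of $C$.
In particular, $C$ is linked to $v$ if $C$ itself meets $B(v,R)$.

\begin{Lemma}\label{sparse}
Whp a uniformly random $F\in\Omega_{H_0}$ has the following properties.
\begin{enumerate}[(a)]
\item Every piece has at most $L$ vertices.
\item For every $v$, at most $2K$ strands of $B(v,R)$ belong to pieces that have more than one strand
in this ball.
\item Fewer than $K$ stray cycles are linked to any one vertex.
\end{enumerate}
\end{Lemma}

This is our counterpart of the density bounds in~\cite[Section 3]{FP}. The ball $B(v,R)$ is a tree.
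When we add a piece that meets it, the excess of edges over vertices grows by one for each strand
beyond the first, and by one more if the piece is a cycle. So (b) and (c) bound the total excess by $3K$.

\pf{Lemma \ref{sparse}}
An \emph{exploration} with centre $v$ has at most $2K$ rounds. Initially only $v$ is \emph{known}.
A round starts from a \emph{root}. This is a vertex within distance $R$ of a known vertex, lying neither
in $\Gamma$ nor on a piece already explored. We reveal the successor of the root, then its successor,
and so on, until we reach $\Gamma$ or come back to the root. In the first case we go on to reveal
predecessors, starting from the root, until we reach $\Gamma$. Each of these runs is a \emph{ray}, and
revealing one edge is a \emph{step}. Roots and ends of revealed edges become known. We stop altogether
if a ray has made $L$ steps without ending. So there are at most $\La^{13}$ steps, and at most
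$\La^{13}$ known vertices.

A \emph{plan} specifies $v$, the number of rounds, and each root. A root is specified by the rank of a
known vertex, in order of appearance, and by its own rank in the ball of radius $R$ about that vertex.
If the prescribed root is not admissible, we stop. There are at most
\begin{equation}\label{plans}
2Kn\,(\La^{13}\La^{400})^{2K}
\end{equation}
plans. Fix one, and at any moment let $H$ consist of $H_0$ and the revealed edges. Given the history,
$F$ is uniform on $\Omega_H$.

Step $t$ is a \emph{return} if steps $t-m+1,\dots,t$ belong to one ray, and step $t$ reaches a vertex
within distance $R$ of a vertex known before step $t-m+1$. Returns are \emph{separated} if any two of
them are at least $m$ steps apart. The exploration is \emph{crowded} once it has $K$ separated returns.

\smallskip\noindent
{\it Thinness.} We claim that, as long as there are no $K+1$ separated returns,
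\begin{equation}\label{thinH}
|V(H)\cap B(w,j)|\le(8+8K)(j+1)^2\qquad\text{for all }w\text{ and all }j\le2r .
\end{equation}
Consider the components that the revealed edges and their ends induce in $B(w,2r)$. They are paths. In
each of them, mark the vertex that the exploration visited first. By (G), two marked vertices on one
ray are more than $m$ steps apart. At most $2K$ marked vertices are roots, and at most $4K$ are reached
during the first $m-1$ steps of a ray.

Take any other marked vertex, apart from the earliest, and say that it is reached at step $t$. The
earliest marked vertex is within distance $4r$ of it, and was known before step $t-m+1$, since
otherwise (G) would put the two in one component. So step $t$ is a return. The returns found in this
way are separated. Hence there are at most $1+6K+K\le8K$ components. Each has at most
$2j+1\le(j+1)^2$ vertices in $B(w,j)$, and \eqref{thinH} follows from \eqref{thinG}.

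\smallskip\noindent
{\it Crowding is unlikely.} Condition on the history before step $t-m+1$, and suppose that it is not
crowded. Then \eqref{thinH} holds during the next $m$ steps. By (G), the current ray has at most one way
to reach a given vertex in exactly $m$ steps. By Lemma~\ref{switch}(i), it does so with probability at
most $(2/k)^m\le\La^{-5000}$. There are at most $\La^{413}$ targets, so step $t$ is a return with
conditional probability at most $\La^{-4500}$.

Sum over the $K$ separated returns that first make the exploration crowded. This bounds the
probability of crowding by $(\La^{13}\La^{-4500})^K$. Multiplying by \eqref{plans} gives at most
$2Kn\La^{-3600K}=o(1)$. Thus whp no plan leads to a crowded exploration.

\smallskip\noindent
{\it Part (a).} Consider the first ray of an exploration, at a moment when it is still running and the
exploration is not crowded. Let $x$ be its current vertex. At least $q/2-\La^{400}\ge q/3$ entries are
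at distance more than $R$ from $x$. Fix such an entry $y$, and take a $P$-bridge $Q$ from $x$ to $y$.
Call $Q$ good if its interior avoids $V(H)$, and no two of its vertices that are more than $4r$ steps
apart are within distance $4r$.

Times $t<t'$ that violate the second condition are distant. Indeed $t'-t>10m$ by (G), while
$t+\ell-t'<2\rho$ would give $\operatorname{dist}(x,y)\le2\rho+4r\le R$. So by Lemma~\ref{bridge}, $Q$
fails to be good with probability at most $50M/k+2\ell^2\La^{-7}$. By \eqref{mix}, there are at least
$k^\ell/(2n)$ good walks from $x$ to $y$.

A good walk $Q$ is a path, with at most $2j+1$ vertices in any ball of radius $j\le2r$. By
\eqref{thinH}, Lemma~\ref{switch}(ii) applies to $H\cup Q$. The events $Q\subseteq F$, for different $y$
and $Q$, are disjoint. So the ray ends within the next $\ell$ steps with conditional probability at least
$$
\frac q3\cdot\frac{k^\ell}{2n}\cdot\Bigl(\frac{1-\eta}k\Bigr)^{\ell}
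\ge\frac{n^{-40\eta/\gamma}}{6\La^9}\ge\La^{-11},
$$
because $\eta=60M/k$ and $k$ is large. The chance that the ray makes $L$ steps, neither ending nor
causing crowding, is thus at most $(1-\La^{-11})^{\lfloor L/\ell\rfloor}\le n^{-2}$. A union bound over
the roots shows that whp every forward ray ends within $L$ steps. This gives (a).

Now let $F$ satisfy (a), and suppose that no plan is crowded. Then all rays end, and we deduce (b) and (c).

\smallskip\noindent
{\it Part (b).} Suppose that (b) fails at $v$. A piece with $j\ge2$ strands has $j-1\ge j/2$ strands
beyond its first. So we can pick at most $K$ pieces that together have at least $K$ such extra strands.
Explore these pieces from roots in $B(v,R)$. For each strand that contains no root, take the first step
that reaches it. By (G), a ray needs more than $m$ steps to pass from one strand to another. So these
steps are separated returns, and the exploration is crowded, a contradiction.

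\smallskip\noindent
{\it Part (c).} Suppose that $K$ stray cycles are linked to $v$. First explore the pieces that link
them, at most $K$ in number, from roots in $B(v,R)$. Then explore those of the $K$ cycles that remain.
Each has a vertex within distance $R$ of a known vertex, which serves as its root. Every cycle is longer
than $m$, so the step that closes it is a return. These $K$ returns lie on different rays, and hence are
separated. This is again a contradiction.\qed

\section{Stray cycles can be rotated away.}\label{absorb}

We use the Lov\'asz local lemma in the following form. Let each of finitely many bad events $E$ be
determined by a nonempty set $V(E)$ of variables from an independent family. If
\begin{equation}\label{LLL}
\sum_{E:\,v\in V(E)}\pr(E)\,e^{|V(E)|}\le\frac12\qquad\text{for every variable }v,
\end{equation}
then with positive probability no bad event occurs. This is the general local
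lemma~\cite[Chapter 5]{AS} with $x_E=\pr(E)e^{|V(E)|}$, since $1-x\ge e^{-2x}$ on $[0,1/2]$.

Fix $F\in\Omega_{H_0}$ as in Lemma~\ref{sparse}, and choose a vertex $v_C$ on each stray cycle $C$.

\begin{Lemma}\label{walks}
There are closed $T_F$-walks $v_C=x^C_0,x^C_1,\dots,x^C_\ell=v_C$, one for each stray cycle $C$, such
that the vertices $x^C_t$, taken over all $C$ and all $0\le t<\ell$, lie outside $\Gamma$ and on pairwise
different pieces.
\end{Lemma}

\pf{Lemma \ref{walks}}
Take independent $T_F$-bridges from $v_C$ to $v_C$. Below, all times lie in $[0,\ell)$. Let $E_C$ be the
event that some $x^C_t$ is in $\Gamma$, or that $x^C_t$ and $x^C_{t'}$ lie on one piece for some $t<t'$.
For $C'\ne C$, let $E_{CC'}$ be the event that $x^C_t$ and $x^{C'}_{t'}$ lie on one piece for some $t,t'$.

Call a vertex $w$ \emph{exceptional} if it lies on a piece that has more than one strand in $B(w,4\rho)$.
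If such a $w$ is in $B(v,2r)$, then $B(w,4\rho)\subseteq B(v,R)$, and the piece has more than one strand
in $B(v,R)$ too. By Lemma~\ref{sparse}(b) and (G), the set of exceptional vertices is therefore thin.

Suppose that $x^C_t$ and $x^C_{t'}$ lie on one piece, where $t<t'$ are not distant. Along the closed walk
they are joined by between $1$ and $2\rho$ rotations. So the shortest path between them has length at most
$4\rho$ and contains an edge outside $F$. Hence $x^C_{t'}$ is exceptional. Apply Lemma~\ref{bridge}(ii) to
$V(\Gamma)$ and to the exceptional set, and Lemma~\ref{bridge}(iii) to the distant pairs. We obtain
\begin{equation}\label{EC}
\pr(E_C)\le100M/k+2\ell^2L\La^{-15}=100M/k+o(1).
\end{equation}

Next fix $C$. Let $p(t,t')$ be the expected number of $C'\ne C$ for which $x^C_t$ and $x^{C'}_{t'}$ lie on
one piece. There are three cases.

\smallskip\noindent
{\it Case $|t'|\ge\rho$.} Say that $t'\le\ell/2$; otherwise use $T^\top$. For any $u$, the cycles $C'$ with
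$v_{C'}\in B(u,2\rho)$ are linked to $u$, so there are fewer than $K$ of them. By \eqref{free},
\eqref{spread} and the fact that the columns of $T$ sum to $1$, every vertex $w$ satisfies
$$
\sum_{C'}\pr(x^{C'}_{t'}=w)\le2\sum_u\Bigl(\sum_{C'}T^\rho(v_{C'},u)\Bigr)T^{t'-\rho}(u,w)
\le2K\La^{-15}.
$$
Summing over the vertices $w$ of the piece of $x^C_t$ gives $p(t,t')\le2KL\La^{-15}$.

\smallskip\noindent
{\it Case $|t'|<\rho\le|t|$.} Condition on the bridges of all $C'\ne C$. Let $f(x)$ count those $C'$ for
which $x$ is on the piece of $x^{C'}_{t'}$. That piece comes within distance $2\rho$ of $C'$. So only
cycles linked to $w$ contribute to $f$ on $B(w,2\rho)$, and the sum of $f$ over this ball is at most $KL$.
Lemma~\ref{bridge}(i) again gives $p(t,t')\le2KL\La^{-15}$.

\smallskip\noindent
{\it Case $|t|,|t'|<\rho$.} Only the cycles $C'$ linked to $v_C$ contribute, and there are fewer than $K$
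of them. Fix one, and let $a=\max\{|t|,|t'|\}$. If $a=0$, the two vertices lie on the different pieces $C$
and $C'$. Otherwise, say that $a=|t|$, and condition on $x^{C'}_{t'}$. By Lemma~\ref{sparse}(b), its piece
has at most $2K(4a+1)$ vertices in $B(v_C,2a)$. By Lemma~\ref{bridge}(i), $x^C_t$ is one of them with
probability at most $4K(4a+1)(k-1)^{-a}$. The case $a=|t'|$ is symmetric. Each value of $a$ comes from $8a$
pairs $(t,t')$.

\smallskip
Adding up the three cases,
\begin{equation}\label{ECC}
\sum_{C'\ne C}\pr(E_{CC'})\le2\ell^2KL\La^{-15}+K\sum_{a\ge1}\frac{32Ka(4a+1)}{(k-1)^a}
\le\frac{200K^2}k+o(1).
\end{equation}
Each bad event depends on at most two bridges. For large $k$, the bounds \eqref{EC} and \eqref{ECC}
imply \eqref{LLL}.\qed

\pf{Theorem \ref{girth}}
Switch along all the walks of Lemma~\ref{walks} at once. Their vertices are distinct and lie outside
$\Gamma$, so the result is a $1$-factor $F'\supseteq H_0$. At most one vertex of each piece has changed its
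successor, and on a stray cycle $C$ this vertex is $v_C$.

We claim that every cycle of $F'$ meets $\Gamma$. No stray cycle of $F$ has survived, so we need only
consider a cycle that contains a new edge $x^C_t\to(x^C_{t+1})^+$. If $t+1<\ell$, then $x^C_{t+1}$ lies on
a piece that is a path. The rest of this path is unchanged, and leads into $\Gamma$. If $t+1=\ell$, then
the cycle follows $C$ round to $v_C$ and leaves by the new edge $x^C_0\to(x^C_1)^+$, which is the previous
case. Lemma~\ref{merge} completes the proof.\qed

\section{Every strong expander contains a locally sparse one.}\label{sparsify}

It remains to reduce Theorem~\ref{main} to Theorem~\ref{girth}. Put $\alpha=10^{-5}$, let $\kappa$ be a
sufficiently large constant integer, and let $k=24\kappa$.

\begin{Lemma}\label{sub}
Suppose that $n\ge n_1(\kappa)$, and that $X$ is doubly stochastic with $\sigma_2(X)\le\eps\le\alpha/\kappa$.
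Then the digraph of $X$ has a $k$-regular spanning subdigraph whose girth is at least $\frac13\log_kn$ and
whose second singular value is at most $(1-2\gamma)k$.
\end{Lemma}

\pf{Lemma \ref{sub}}
For vertex sets $Y,Z$, the sum $X(Y,Z)$ of the corresponding entries satisfies
\begin{equation}\label{eml}
\bigl|X(Y,Z)-|Y||Z|/n\bigr|\le\eps\sqrt{|Y||Z|}.
\end{equation}
Let each vertex $v$ make $200\kappa$ \emph{out-choices}, each of which is the edge $v\to y$ with probability
$X(v,y)$. Let it also make $200\kappa$ \emph{in-choices}, each of which is the edge $y\to v$ with probability
$X(y,v)$. All choices are independent. The first $\kappa$ choices of each type are \emph{primary}, and the
others are \emph{secondary}. We first show that, with positive probability, the resulting multidigraph has
four properties.
\begin{itemize}
\item[(S1)] Its girth is at least $g=\frac13\log_kn$. In particular it has no loops or repeated edges.
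\item[(S2)] Every set $Y$ with $|Y|\le3\alpha n$ spans at most $\kappa|Y|$ edges.
\item[(S3)] Every vertex has in- and out-degree at most $11\kappa$ in the primary edges.
\item[(S4)] If $|Y|\ge\alpha n$ and $|Z|\ge n/4$, then at least one eighth of the primary out-choices made
by $Y$ select a vertex of $Z$. The same is true of the secondary out-choices, and of both kinds of
in-choices.
\end{itemize}
We regard all choices of one vertex as a single variable. For each property we define bad events, and show
that they contribute at most $1/8$ to the sum in \eqref{LLL} for a given vertex $v$. The expected number of
choices that join $u$ and $w$ is at most $W(u,w)$, where $W=400\kappa(X+X^\top)$. The matrix $W$ is
symmetric with row sums $800\kappa$, and its other eigenvalues are at most $800\kappa\eps$ in absolute value.

\smallskip\noindent
{\it (S1).} A bad event says that $j<g$ specified choices form a specified cycle. It depends only on
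vertices of that cycle. The cycles of length $j$ through $v$ have total probability at most
$W^j(v,v)\le(800\kappa)^j(1/n+\eps^j)$. Since $800e\kappa\le k^2$ and $800e\kappa\eps\le0.03$, the
contribution is at most
$$
\sum_{1\le j<g}(800e\kappa)^j(1/n+\eps^j)\le gn^{-1/3}+0.04\le1/8 .
$$

\noindent
{\it (S2).} If (S2) fails, it fails for a connected set $Y$, say of size $s$. A bad event specifies $s-1$
choices that form a spanning tree of $Y$, and $j=(\kappa-1)s$ further choices inside $Y$, together with
their values. It depends only on vertices of $Y$. The trees containing $v$ have total probability at most
$4^s(800\kappa)^s$, as there are at most $4^s$ rooted plane trees with $s$ vertices. By \eqref{eml}, the
expected number of choices inside $Y$ is $400\kappa X(Y,Y)\le1600\alpha\kappa s$. So the further choices
give a factor of at most
$$
(1600\alpha\kappa s)^j/j!\le(3200e\alpha)^j\le10^{-j}.
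$$
The contribution is at most $\sum_{s\ge1}(3200e\kappa\cdot10^{1-\kappa})^s\le1/8$.

\smallskip\noindent
{\it (S3).} A bad event says that $10\kappa$ specified primary choices of one type all select a specified
vertex. It depends on the vertices that make these choices. Since $X$ is doubly stochastic, the
contribution is at most
$$
2\kappa\cdot\frac{\kappa^{10\kappa-1}}{(10\kappa-1)!}\cdot e^{10\kappa}
\le20\kappa\,(e^2/10)^{10\kappa}\le1/8 .
$$

\noindent
{\it (S4).} The failure of (S4) is a single bad event, depending on all $n$ variables. For $Y,Z$ as in (S4),
\eqref{eml} gives $X(Y,Z),X(Z,Y)\ge|Y|/5$. By the Chernoff bound, the contribution is at most
$e^n\cdot4\cdot4^n\exp(-\kappa\alpha n/100)\le1/8$.

\smallskip
Fix an outcome that satisfies (S1)--(S4). We complete the primary edges to a $k$-regular digraph by adding
secondary edges. Let $f^+(v)$ and $f^-(v)$ be the missing out- and in-degree at $v$. By (S3) they lie in
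$[k/2,k]$. The two functions have the same total $\Phi$, and $\Phi\ge kn/2$. By the max-flow min-cut
theorem, a completion exists if, for all $Y,Z$, the number $e'(Y,Z)$ of secondary edges from $Y$ to $Z$
satisfies
\begin{equation}\label{ore}
e'(Y,Z)\ge f^+(Y)+f^-(Z)-\Phi .
\end{equation}
By symmetry assume that $|Y|\le|Z|$. We may also assume that the right side is positive, which forces
$|Z|>n/4$. The right side equals $f^+(Y)-f^-(Z^c)$, so it is at most $k|Y|$, and $|Z^c|<2|Y|$. If
$|Y|\ge\alpha n$, then (S4) gives $e'(Y,Z)\ge199\kappa|Y|/8\ge k|Y|$. Otherwise, (S2) applied to
$Y\cup Z^c$ gives $e'(Y,Z)\ge(199-3)\kappa|Y|\ge k|Y|$. This proves \eqref{ore}. Let $D$ be a completion,
and let $A$ be its adjacency matrix. The girth condition is (S1).

Finally, $\sigma_2(A)$ is the second largest eigenvalue of the $k$-regular bipartite graph with biadjacency
matrix $A$. Take a set of at most $n$ of its $2n$ vertices, made up of a set $Y$ of tails and a set $Z$ of
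heads. By symmetry assume that $|Y|\ge|Z|$, so that $|Z|\le n/2$. If $|Y|<\alpha n$, then by (S2) at least
$(k-2\kappa)|Y|$ edges go from $Y$ to $Z^c$. Otherwise, by (S4), at least $\kappa|Y|/8$ primary edges do so.
In both cases at least $k(|Y|+|Z|)/384$ edges leave the set.

The discrete Cheeger inequality~\cite[Theorem 2.4]{HLW} states that a $k$-regular graph with edge expansion
$\beta$ has second largest eigenvalue at most $k-\beta^2/(2k)$. Hence
$$
\sigma_2(A)\le k-\frac{k}{2\cdot384^2}\le(1-2\gamma)k .\qed
$$

\pf{Theorem \ref{main}}
Fix $\kappa$ large enough for Lemma~\ref{sub}, with $k=24\kappa\ge k_0$. Let
$n_2=\max\{n_0(k),n_1(\kappa)\}$ and $\eps=\min\{\alpha/\kappa,1/n_2\}$. If $n<n_2$, then every entry of $X$
is at least $1/n-\eps>0$, and the digraph is complete. If $n\ge n_2$, apply Lemma~\ref{sub} and then
Theorem~\ref{girth}.\qed

\begin{Remark}
The smallness of $\eps$ is used only in Lemma~\ref{sub}, and that lemma fails under a weak spectral gap.
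Take a large non-bipartite cubic Ramanujan graph. Replace each vertex by $t$ vertices, and each edge by all
edges in both directions between the two classes. The resulting digraph has degree $d=3t$ and
$\sigma_2\le0.95d$. Its balls of radius $a$ have only $O(t2^a)$ vertices, so for $k\ge2$ the girth of a
$k$-regular subdigraph is bounded in terms of $t$. We have not determined whether
$\sigma_2\le(1-\delta)d$ and $d\ge d_0(\delta)$ already force a directed Hamilton cycle. For undirected
graphs this is the conjecture discussed in~\cite{Mu}.
\end{Remark}

\end{document}
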